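\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}

\title{Depth First Search in a Constant Number of Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Ot}{\tilde{O}}
\newcommand{\II}{{\cal I}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\maketitle

\begin{abstract}
Computing a depth first search (DFS) tree is a long-standing challenge in graph streaming. For an undirected graph on $n$ vertices, the best published algorithms take $\Ot(\sqrt n)$ passes when the space is $\Ot(n)$. With a constant number of passes they use about $n^{3/2}$ space, and about $n^2$ space if edges can be deleted.

We show that a constant number of passes and $O(n^{1+\epsilon})$ space suffice for every constant $\epsilon>0$, even in streams with deletions. More generally, with $\Ot(nk)$ space our randomized algorithm takes $O((\log n/\log k)^2)$ passes. If the edges arrive in random order, it needs only \emph{two} passes and $\Ot(n)$ space.

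Both results rest on a new structural fact. Every graph has a subgraph with $\Ot(n)$ edges that contains a DFS tree of the whole graph from every root, and this remains true after arbitrary edges are added to both graphs. Our algorithms construct this subgraph, and begin the search only after the last pass.
\end{abstract}

\section{Introduction}
Depth first search (DFS) underlies the classical linear time algorithms for biconnectivity, strong connectivity and planarity~\cite{Tarjan72,HT74}. In an undirected graph its outcome is easy to describe: a rooted spanning tree is a DFS tree exactly when every edge of the graph joins a vertex to one of its ancestors. This paper asks how many passes over the edges are needed to find such a tree when the graph does not fit in memory.

In the graph streaming model~\cite{FKMSZ05}, the $n$ vertices are known and the edges arrive as a stream, which may be read several times. An \emph{insertion-only} stream lists the edges. A \emph{dynamic} stream is a sequence of insertions and deletions whose net result is the graph. The order is adversarial unless stated otherwise. An algorithm is \emph{semi-streaming} if it uses $\Ot(n)$ space, where $\Ot$ hides factors polylogarithmic in $n$. It is also standard to allow $O(n^{1+\epsilon})$ space. Problems such as maximal matching can then be solved in a constant number of passes, even in dynamic streams~\cite{LMSV11,AGM12}.

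Nothing comparable has been known for DFS. Khan and Mehta~\cite{KM19} gave the first algorithm with a sublinear number of passes, taking $\lceil n/k\rceil$ passes with $O(nk)$ space. Chang, Farach-Colton, Hsu and Tsai~\cite{CFHT20} adapted the parallel algorithm of Aggarwal and Anderson~\cite{AA88}. For $p$ up to $\Ot(\sqrt n)$, they obtained $p$ passes with $\Ot(n^2/p^2)$ space in insertion-only streams, and with $\Ot(n^3/p^4)$ space in dynamic streams. Very recently, Cheung, Tsai and Yen~\cite{CTY26} showed that for a single pass, $O(n^{3/2}\log n)$ bits suffice in insertion-only streams and $\Omega(n^2)$ bits are necessary in dynamic streams. To our knowledge, no constant number of passes was known to bring the space below $n^{3/2}$.

The approach of~\cite{AA88} has a built-in obstacle. It finds a path whose removal halves the graph, and recurses on the remaining components. The vertex at which a component must be entered depends on the path above it. Hence the $\log n$ levels of the recursion are executed one after another, however quickly a single path can be found. We avoid this by preparing paths that can be traversed in an almost fixed order \emph{wherever} the search enters them.

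We borrow several ideas. Cheung, Tsai and Yen~\cite{CTY26} observed that a ladder has such traversals, so that an outside vertex needs to keep only two of its edges to a ladder. Our Section~\ref{sec:guarded} is a variant of their argument. Ladders exist only in dense graphs, since a graph with $\Omega(n^{3/2})$ edges need not contain a $4$-cycle. Our main contribution is a replacement that is available at every density, together with a way to merge its copies. We also use the halving paths of~\cite{AA88}, the filtering technique of Lattanzi et al.~\cite{LMSV11}, and Jaeger's construction of a closed spanning trail from two spanning trees~\cite{Jaeger79}.

\subsection{Our Results}
Our main result is the following trade-off between space and passes.

\begin{theorem}\label{thm:main}
Given an undirected graph as a dynamic stream and a parameter $2\le k\le n$, a DFS tree can be computed with high probability in $O((\log n/\log k)^2)$ passes using $\Ot(nk)$ space. In particular, for every constant $\epsilon>0$, $O(1/\epsilon^2)$ passes and $O(n^{1+\epsilon})$ space suffice.
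\end{theorem}

For semi-streaming space the bound is $O((\log n/\log\log n)^2)$ passes. In dynamic streams this cannot be lowered to a constant. The internal vertices of a DFS forest form a vertex cover~\cite{Savage82}. Joining each of them to one child gives disjoint paths, and alternate edges of these paths form a matching of at least half the maximum size. Any constant-factor approximate matching requires $\Omega(\log\log n)$ semi-streaming passes in dynamic streams~\cite{ABKNS25}, so DFS does too. In random order streams, however, we get constant passes and semi-streaming space together.

\begin{theorem}\label{thm:random}
Given the edges of an undirected graph in uniformly random order, a DFS tree can be computed with high probability in two passes using $\Ot(n)$ space. The order of the second pass may be arbitrary.
\end{theorem}

Both algorithms run in polynomial time, and the root may be chosen after the last pass. They work by constructing the following sparsifier.

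\begin{theorem}\label{thm:sparsifier}
Every undirected graph $G$ on $n$ vertices has a subgraph $H$ with $\Ot(n)$ edges and the following property. For every set $F$ of additional edges, possibly on new vertices, such that $G+F$ is connected, and for every root $r$, the graph $H+F$ contains a DFS tree of $G+F$ rooted at $r$. This tree can be found in $\Ot(n)+O(|F|)$ time from $F$, $r$ and an $\Ot(n)$-bit summary of $G$.
\end{theorem}

Earlier structures for reporting a DFS tree after insertions~\cite{BCCK16,CDWZZ18} are built on the entire edge set. Theorem~\ref{thm:sparsifier} also shows that when the edges are divided between two players, one message of $\Ot(n)$ bits lets the receiver output a DFS tree. So the usual two-party one-way reductions cannot rule out a single-pass semi-streaming algorithm for insertion-only streams.

\subsection{Overview}
Section~\ref{sec:prelim} collects notation and sampling tools. Section~\ref{sec:guarded} introduces \emph{guarded paths}. A guarded path comes with a separate connected set, its guard, which lets the search cover the path from any entry point. Given disjoint guarded paths, we contract their guarded vertices and keep four edges for each edge of the contracted graph. These edges and the paths with their guards suffice to compute a DFS tree. The task is thus to find guarded paths whose contraction is sparse.

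Section~\ref{sec:bundles} finds \emph{bundles}, which are paths with $O(\log n)$ guards each. We use the halving recursion here, but on a random sample of the edges, so that all of its levels together cost one pass. The price is that edges outside the sample can make one vertex adjacent to many bundles. Section~\ref{sec:merge} repairs this by using such vertices to link bundles together. Bundles that become well connected are merged into one guarded path with the help of their spare guards.

Vertices spent on guards and links are not contracted, so we must pay for all their edges. Section~\ref{sec:final} therefore proceeds in phases of decreasing degree. With $O(\log n/\log k)$ phases of $O(\log n/\log k)$ passes each, we obtain Theorem~\ref{thm:main}. These passes only need to see a representative part of the edge set. In random order they can all be run on consecutive blocks of the first pass, which gives Theorem~\ref{thm:random}.

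\section{Preliminaries}\label{sec:prelim}
Let $G=(V,E)$ be a simple undirected graph on $n$ vertices, with $n$ sufficiently large. We assume connectivity only when a spanning tree is requested. A disconnected input is handled by adding a root adjacent to every vertex. Two vertices of a rooted tree are \emph{comparable} if one is an ancestor of the other, where a vertex counts as its own ancestor. Dynamic streams have polynomial length. \emph{With high probability} (w.h.p.) means with failure probability at most $n^{-a}$, for any fixed $a$. We use the following notation.
\begin{itemize}
\itemsep0em
\item $\ell=\lceil\log_2 n\rceil$ and $\lambda=128\ell^2$.
\item For $X\subseteq W\subseteq V$, $e_W(X)$ is the number of edges of $G[W]$ with an end in $X$.
\item A vertex set is \emph{connected} if it induces a connected subgraph. It \emph{dominates} a set $Z$ if every vertex of $Z$ has a neighbour in it.
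\item Until the proof of Theorem~\ref{thm:main}, $k$ satisfies $\ell^C\le k\le n$ for a large constant $C$. The factors hidden in $\Ot$ do not depend on $k$ or $C$, so each of them can be assumed smaller than $k$.
\end{itemize}

We sample edges with $\ell_0$-samplers.

\begin{lemma}[\cite{JST11}]\label{lem:l0}
Let $B$ be a set of vertex pairs whose membership can be tested from memory, and let $s\le n^{O(1)}$. One pass over a dynamic stream with $\Ot(s)$ additional space draws $s$ independent uniform samples from the edges in $B$, or reports that there are none. The error in total variation distance is an arbitrarily small inverse polynomial.
\end{lemma}

By taking $O(s\log n)$ samples, we can also retrieve w.h.p.\ all edges in $B$ when there are at most $s$ of them.

Our analysis takes union bounds over sets of vertex pairs with short descriptions. Only three kinds of sets occur:
\begin{itemize}
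\itemsep0em
\item the pairs inside a set $W$ that meet a set $X$, described by at most $3n$ bits;
\item the pairs split by a partition of a subset of $V$, described by $O(n\ell)$ bits;
\item the unsettled pairs of a filter (defined below), described by its state.
\end{itemize}
The decoding is fixed in advance, so fewer than $2^{b+1}$ sets have a description of at most $b$ bits. We call these sets \emph{$b$-describable}, and always take $b\ge n$.

\begin{lemma}\label{lem:sample}
Draw $s$ independent uniform samples from an edge set $E_0$. W.h.p., every $b$-describable set $B$ that contains no sample satisfies $|B\cap E_0|\le 3b|E_0|/s$.
\end{lemma}
\begin{proof}
A set violating the bound is missed with probability at most $e^{-3b}$, and $\sum_{b\ge n}2^{b+1}e^{-3b}\le 2^{-n}$.
\end{proof}

The next notion lets us treat adversarial and random order together.

\begin{definition}
A set $E'\subseteq E$ is a \emph{view} if $|B\cap E|\le\lambda(|B\cap E'|+b)$ for every $b\ge n$ and every $b$-describable set $B$.
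\end{definition}

A \emph{pass over a view} shows the algorithm the edges of some view. Different passes may show different views, chosen independently of the algorithm's coins. The set $E$ is itself a view, and a reader interested only in Theorem~\ref{thm:main} may take $E'=E$ throughout.

A \emph{$b$-bit filter} is a deterministic procedure that receives edges of $G$ one at a time and always has a state of at most $b$ bits. Its state determines a set of \emph{settled} pairs. This set never shrinks and contains every edge received so far. The following is the filtering argument of~\cite{LMSV11}.

\begin{lemma}\label{lem:filter}
With $O(\log_k n)$ passes over views and $\Ot(bk^2)$ space, a $b$-bit filter can w.h.p.\ be brought to a state with $O(\lambda b)$ unsettled edges in $E$. One more pass over all of $E$ settles every edge.
\end{lemma}
\begin{proof}
In each pass, sample $bk^2$ unsettled edges of the view $E'$ and feed them to the filter. Let $B$ and $B'\subseteq B$ be the unsettled pairs before and after. The set $B'$ is $O(b)$-describable and contains no sample. Lemma~\ref{lem:sample} gives $|B'\cap E'|=O(|B\cap E|/k^2)$. Since $E'$ is a view,
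\[ |B'\cap E|\le |B\cap E|/k+O(\lambda b). \]
After $\lceil 2\log_k n\rceil$ passes, $O(\lambda b)$ unsettled edges remain. A pass over $E$ retrieves them all, and we feed them to the filter.
\end{proof}

Finally, we use the arboricity theorem.

\begin{lemma}[Nash-Williams~\cite{NW64}]\label{lem:nw}
The edges of a loopless multigraph can be partitioned into three forests if and only if every $t\ge1$ vertices span at most $3(t-1)$ edges.
\end{lemma}

\section{Guarded paths}\label{sec:guarded}

\begin{definition}
A \emph{guarded path} $(P,I,R)$ consists of a path $P=p_1,\dots,p_s$ of $G$, a set $I\subseteq V(P)$ of \emph{hidden} vertices with $p_1\in I$, and a connected set $R$, the \emph{guard}, that is disjoint from $P$ and dominates $I$.
\end{definition}

A \emph{system} is a family of guarded paths whose sets $V(P)\cup R$ are pairwise disjoint. Its \emph{nodes} are the hidden sets $I$ and the singletons of all other vertices, so the nodes partition $V$. Its \emph{cost} is the number of pairs of distinct nodes joined by an edge of $G$. We store a system through its \emph{skeleton}, which has $O(n)$ edges: the paths, a spanning tree of each guard, and one edge from each hidden vertex to its guard.

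For each $x\in V(P)\cup R$ we define a path in the skeleton, called the \emph{route} from $x$.
\begin{itemize}
\itemsep0em
\item If $x\in R$, go through $R$ to $p_1$ and follow $p_1,\dots,p_s$.
\item If $x=p_i$, follow $p_i,p_{i-1},\dots,p_1$. If some hidden vertex comes after $p_i$ on $P$, let $p_j$ be the first one. Go from $p_1$ through $R$ to $p_j$, and follow $p_j,\dots,p_s$.
\end{itemize}

\begin{lemma}\label{lem:route}
Every route is a simple path containing $I$. For every nonempty $J\subseteq I$, the last vertex of $J$ on the route is either the first or the last vertex of $J$ on $P$.
\end{lemma}
\begin{proof}
The first claim is immediate. If $x\in R$, or if $x=p_i$ and $J$ has a vertex after $p_i$, the route meets $J$ last at its last vertex on $P$. Otherwise $J\subseteq\{p_1,\dots,p_i\}$ is visited in reverse order.
\end{proof}

For every ordered pair $(\alpha,\beta)$ of distinct adjacent nodes, consider the vertices of $\alpha$ that have a neighbour in $\beta$. Take the first and the last of them along the path of $\alpha$ (the only one, if $\alpha$ is a singleton). From each, keep one edge to $\beta$. The kept edges form a \emph{certificate}, whose size is at most four times the cost.

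\begin{lemma}\label{lem:dfs}
Let $H$ be the union of the skeleton and a certificate of a system. Let $F$ be a set of additional edges with $G+F$ connected. For any root $r$, a DFS tree of $G+F$ can be computed in time linear in the size of $H+F$, using only edges of $H+F$.
\end{lemma}
\begin{proof}
Run DFS on $H+F$ from $r$ with one extra rule. When a vertex $x$ is the first vertex of some set $V(P)\cup R$ to be discovered, the search immediately follows the route from $x$. This is a legal DFS, because the other vertices of the route are unvisited and belong to no other guarded path. Let $T$ be the resulting tree. Each node lies in one component of $H$, and adjacent nodes are joined in $H$. Hence $T$ is spanning. The ends of every edge of $H+F$ are comparable in $T$, and every route that was followed is a downward path of $T$.

Let $uv\in E$, with $u$ in node $\alpha$ and $v$ in node $\beta$. If $\alpha=\beta$, then $u$ and $v$ lie on one route and are comparable. Otherwise we name the ends so that either $\beta$ is a singleton, or both nodes are hidden sets and the route of $\alpha$ is followed first. Let $u^*$ be the last visited vertex of $\alpha$ with a neighbour in $\beta$. Then $u$ is an ancestor of $u^*$. By Lemma~\ref{lem:route}, $H$ contains an edge $u^*v^*$ with $v^*\in\beta$.

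If $\beta$ is a singleton, then $v=v^*$ is comparable with $u^*$. A descendant of $u^*$ is a descendant of $u$, and any two ancestors of $u^*$ are comparable. So $v$ is comparable with $u$.

In the other case, $v^*$ is visited after $u^*$, so it is a descendant of $u^*$. The route of $\beta$ is a downward path that contains $v^*$ and avoids $u^*$. It therefore lies entirely below $u^*$, and $v$ is a descendant of $u$.
\end{proof}

\section{Extracting bundles}\label{sec:bundles}
It remains to find a system of small cost. We first find paths with many guards, which will be needed for merging. Let $\kappa=40(\ell+1)$.

\begin{definition}
A \emph{bundle} is a path together with $\kappa$ pairwise disjoint connected sets, its \emph{guards}, each of which is disjoint from the path and dominates it.
\end{definition}

We store a bundle with a spanning tree of each guard and an edge from each path vertex to each guard. Disjoint bundles thus take $\Ot(n)$ space in total.

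During the construction, each vertex is \emph{free}, \emph{hidden} or \emph{exposed}. All vertices start free. A vertex becomes hidden when it is put on the path of a bundle. Free and hidden vertices may become exposed, and an exposed vertex is a singleton node of the final system. Let $W$ be the set of free vertices. With $\tau=3\lambda(\ell+1)n$, we maintain the following relaxed bound on its maximum degree.

\medskip
\noindent\fbox{\parbox{0.97\linewidth}{\textbf{Invariant $\II(\Delta)$:} every $X\subseteq W$ satisfies $e_W(X)\le\Delta|X|+\tau$.}}
\medskip

Removing vertices from $W$ preserves the invariant. In this section and the next, we fix $k^3<\Delta\le n$, assume $\II(\Delta)$, and put
\[ Q=nk^3/\Delta . \]
We can afford to expose $\Ot(Q)$ vertices, because they touch only $\Ot(nk^3)$ edges of $G[W]$.

\subsection{Algorithm}
We are given a set $A\subseteq W$ with $|A|>Q$, and wish to remove most edges at $A$ from $G[W]$. Put $d=\Delta|A|/(nk^3)$. Then $d>1$, $|A|/d=Q$ and $d\le\Delta/k^3$.

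Before the pass we choose $\kappa(\ell+1)$ independent random subsets of $W$, called \emph{pools}. For a large constant $c$, a pool contains each vertex of $A$ with probability $\min\{1,c\ell/d\}$, and each other vertex of $W$ with probability $\min\{1,c\ell k^3/\Delta\}$. All choices are independent. W.h.p.\ every pool has $O(Q\ell)$ vertices.

Let $E'$ be the view, and let $E_A$ be the set of edges of $E'$ inside $W$ that have an end in $A$. Since $\tau\le nk^3<\Delta|A|$, the invariant gives $|E_A|\le2\Delta|A|=2ndk^3$. During the pass we collect
\begin{itemize}
\itemsep0em
\item all edges of $E'$ inside $W$ that touch a pool, of which there are $\Ot(nk^3)$;
\item $nk^3$ uniform samples from $E_A$, which form a graph $S$ on $W$.
\end{itemize}

The rest is done in memory. We maintain a set $U$, initially $W$, and call the components of $S[U]$ \emph{parts}. There are rounds $j=1,\dots,\ell+1$. At the start of round $j$, every part has at most $n/2^{j-1}$ vertices. In this round a part is \emph{big} if it has more than $n/2^j$ vertices. Thus a part present at the start of the round contains at most one big part at any later time.

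A round begins with $\kappa$ \emph{steps}. Each step takes a new pool $Y$ and does the following for every big part $Z$.
\begin{enumerate}
\item \emph{Drop} from $U$ every vertex of $Z\setminus Y$ that has no $E'$-neighbour in $Z\cap Y$. Dropped vertices stay free. Expose $Z\cap Y$ and remove it from $U$.
\item If the rest of $Z$ contains a big part $Z'$, give each $v\in Z'$ an $E'$-neighbour $\pi(v)\in Z\cap Y$. The pairs $\pi(u)\pi(v)$, taken over the edges $uv$ of $S[Z']$, form a connected graph on $\pi(Z')$. Choose a spanning tree of it. For each tree edge, take one edge $uv$ that gives rise to it, expose $u$ and $v$, and remove them from $U$. These vertices together with $\pi(Z')$ form a connected set that dominates $Z'$. Record it as a guard.
\end{enumerate}

After the $\kappa$ steps, consider a part $Z^*$ that is still big. In every step it was contained in one of the sets $Z'$, so it has $\kappa$ disjoint guards. Distinct big parts have disjoint guards, since they lie in distinct parts from the start of the round. Compute a DFS tree of $S[Z^*]$. Let $P$ be the path from its root to the deepest vertex whose subtree has more than $|Z^*|/2$ vertices. Output $P$ and the $\kappa$ guards as a bundle, mark $P$ as hidden, and remove it from $U$.

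Each component of $S[Z^*]-P$ is a subtree hanging from $P$, and has at most $|Z^*|/2\le n/2^j$ vertices. So the next round can start. After the last round, $U$ is empty.

\subsection{Analysis}

\begin{lemma}\label{lem:bundles}
The algorithm takes one pass over a view and $\Ot(nk^3)$ space. W.h.p.\ it exposes $\Ot(Q)$ vertices and outputs $\Ot(Q)$ disjoint bundles, and the new free set $W'$ satisfies
\[ e_{W'}(A\cap W')=\Ot(\Delta|A|/k^3). \]
\end{lemma}
\begin{proof}
A step with pool $Y$ exposes at most $3|Y|$ vertices, so $\Ot(Q)$ vertices are exposed in total. Guards are nonempty disjoint sets of exposed vertices, so there are $\Ot(Q)$ bundles.

The set $W'$ consists of the dropped vertices. Consider an edge $uv\in E_A$ inside $W'$, where $u$ is dropped no later than $v$. At the start of the step that drops $u$, both ends are in $U$. There are two cases.

\emph{The ends lie in the same part $Z$.} The parts at the start of a step are independent of its pool. Hence w.h.p.\ every vertex dropped from $Z$ has at most $d$ $E'$-neighbours in $A\cap Z$, and at most $\Delta/k^3$ $E'$-neighbours in $Z$. Charge the edge to $u$. If $u\notin A$, then $v\in A$, so $u$ receives at most $d$ charges. If $u\in A$, it receives at most $\Delta/k^3$. The total is at most $nd+|A|\Delta/k^3=2nd$.

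\emph{The ends lie in different parts.} For each step, the set of pairs in different parts is $O(n\ell)$-describable and contains no edge of $S$. By Lemma~\ref{lem:sample}, it contains $O(n\ell)\cdot|E_A|/(nk^3)=O(nd\ell)$ edges of $E_A$. There are $O(\ell^2)$ steps.

So $\Ot(nd)$ edges of $E'$ lie inside $W'$ and meet $A$. Since $E'$ is a view and $d>1$, the same bound holds for $E$. Finally, $nd=\Delta|A|/k^3$.
\end{proof}

\section{Merging bundles}\label{sec:merge}
Let $W_0$ be a set that satisfied $\II(\Delta)$ when it was the free set. Suppose that since then we have extracted $N=\Ot(Q)$ disjoint bundles from it and exposed $\Ot(Q)$ of its vertices, including all the guards. In this section, the words free, hidden and exposed refer only to vertices of $W_0$. We combine the bundles into guarded paths so that, on average, a vertex is adjacent to few of them. The combination is computed by a filter.

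\subsubsection*{Groups and links}
The bundles are partitioned into \emph{groups}, initially singletons. We shall join groups by links, and creating a link exposes some vertices of the bundle paths. A bundle can tolerate only $O(\ell)$ such losses. We spread the losses by means of ranks.

The \emph{load} of a bundle is the number of exposed vertices on its path, and its \emph{level} is $\lfloor\text{load}/20\rfloor$. The \emph{rank} of a group is the largest level of its bundles. A hidden vertex has the rank of its group, and a free vertex has rank $0$. Ranks never decrease.

A \emph{link of rank $r$} is created from a path $x,w,y$ of three unexposed vertices such that
\begin{itemize}
\itemsep0em
\item $x$ and $y$ are hidden and lie in different groups, both of rank $r$;
\item $\rank(w)\le r$.
\end{itemize}
Creating the link exposes all three vertices, so links are vertex-disjoint. We regard the link as an edge between the bundles of $x$ and $y$. A set of groups \emph{spans} the links that join two different groups of the set. After creating a link we apply the following rule for as long as possible.

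\medskip
\noindent\fbox{\parbox{0.97\linewidth}{\textbf{Merge rule:} if some $t\ge2$ groups span $3(t-1)$ links, merge them into one.}}
\medskip

Such a set can be found in polynomial time by matroid partition~\cite{Edmonds65}, applied to the links with one of them doubled.

\begin{lemma}\label{lem:links}
For any sequence of link creations, at most $3N$ links are created, all ranks are at most $\ell$, and all loads are below $20(\ell+1)$. The links inside each group contain three link-disjoint spanning trees on its bundles.
\end{lemma}
\begin{proof}
We first claim that at all times, any $t\ge1$ groups span at most $3(t-1)$ links. Before a link is created, the merge rule does not apply, so the inequality is strict for $t\ge2$. It therefore survives the new link. Now suppose that $t$ groups are merged. A set of $t'$ groups that includes the merged one spans at most $3(t'+t-2)-3(t-1)=3(t'-1)$ links. This proves the claim.

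When $t$ groups merge, the claim and Lemma~\ref{lem:nw} split their $3(t-1)$ links into three spanning trees on these groups. Combining them with the trees inside the groups proves the last assertion by induction.

Let $N_r$ be the number of bundles that ever reach level $r$, so $N_0=N$. Let $L_r$ be the number of links of rank at least $r$. We show that $L_r\le3N_r$. Call a group \emph{high} if its rank is at least $r$. Both end groups of a link counted by $L_r$ are high from its creation onwards. The number $g$ of high groups increases only when a bundle reaches level $r$. Its initial value and its increases thus sum to at most $N_r$. A merge involving $h\ge1$ high groups lowers $g$ by $h-1$. By the claim, it turns at most $3(h-1)$ of the counted links into internal links. At the end, at most $3g$ counted links are not internal. Hence $L_r\le3N_r$, and in particular there are at most $3N$ links.

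Now consider a bundle that reaches level $r+1$. One link exposes at most two vertices of its path, so its load is at most $20r+1$ when it first has level $r$. At least $19$ further vertices of its path are exposed afterwards. Each has rank at least $r$ just before its exposure, so the link that exposes it has rank at least $r$. Therefore $19N_{r+1}\le3L_r\le9N_r$. It follows that $N_r\le N/2^r$, and no level exceeds $\ell$.
\end{proof}

\subsection{Processing of Edges}
Every vertex $v$ keeps a list of \emph{entries}. An entry of $v$ is a stored edge $uv$, where $u$ was hidden when the edge was stored. It \emph{points to} the group that currently contains the bundle of $u$. An entry is \emph{active} until the first moment at which $u$ or $v$ is exposed, or $\rank(v)>\rank(u)$. From then on it is \emph{retired}, but it stays in the list.

A pair of vertices is \emph{settled} if one of the following holds:
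\begin{enumerate}[label=(\alph*)]
\itemsep0em
\item it is not contained in $W_0$, or both of its vertices are free;
\item one of its vertices is exposed;
\item one vertex is hidden, and the other has an entry pointing to its group.
\end{enumerate}
The filter ignores settled edges. It processes an unsettled edge as follows.
\begin{enumerate}
\item Name the ends $u$ and $v$ so that $u$ is hidden and $\rank(v)\le\rank(u)$. Store $uv$ as an active entry of $v$.
\item While some vertex $w$ has two active entries $xw$ and $yw$ with $\rank(x)=\rank(y)$, do the following. If they point to the same group, delete one of them. Otherwise create the link $x,w,y$.
\end{enumerate}

\begin{lemma}\label{lem:entries}
This procedure is an $\Ot(nk^3)$-bit filter, and it holds $\Ot(nk^3)$ entries at all times.
\end{lemma}
\begin{proof}
The links of step 2 meet the required conditions because the two entries are active. The loop ends, since each iteration deletes an entry or exposes vertices. A received edge is settled by step 1. Settled pairs stay settled, since exposure is permanent, groups only merge, and an entry is deleted only when another entry of the same vertex points to the same group. In particular, no edge is stored twice.

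By Lemma~\ref{lem:links}, the set $X$ of exposed vertices has size $\Ot(Q)$. An entry retired through exposure is an edge touching $X$, so there are at most $e_{W_0}(X)\le\Delta|X|+\tau=\Ot(nk^3)$ such entries.

When the loop ends, a vertex has at most one active entry for each of the $\ell+1$ ranks. So it never has more than $\ell+2$ active entries. An entry of $v$ can be retired because of rank only when $\rank(v)$ increases, which happens at most $\ell$ times. Thus $v$ has $O(\ell^2)$ entries that are active or were retired because of rank. The rest of the state takes $\Ot(n)$ bits.
\end{proof}

\subsection{From groups to guarded paths}

\begin{lemma}\label{lem:assemble}
For every group with a hidden vertex, we can construct a guarded path whose hidden set consists of exactly the hidden vertices of the group. All its other vertices are exposed, and the guarded paths of different groups are disjoint.
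\end{lemma}
\begin{proof}
Let $T_1,T_2,T_3$ be the spanning trees given by Lemma~\ref{lem:links}. Each end of a link lies on the original path of a bundle, so it has a neighbour in every guard of that bundle.

Let $R$ consist of the first guard of each bundle of the group and the vertices of the links in $T_1$. This set is connected and dominates the hidden vertices of the group.

To build the path, choose a subset of $T_3$ whose odd-degree bundles are exactly those of $T_2$. A spanning tree has such a subset for any even number of prescribed vertices. The union of this subset with $T_2$ is connected and has even degrees. Take an Euler tour of it, and open the tour at its starting bundle. (For a group with one bundle, the tour is a single visit.) A bundle of load $f$ is visited at most $f/2+1$ times. Its hidden vertices form at most $f+1$ subpaths of its path.

Follow the tour and write down a list of disjoint paths. At the first visit to a bundle, list its hidden subpaths. Between consecutive visits, list the link used, oriented along the tour. For any two consecutive paths in the list, the end of the first and the start of the second lie on the original path of one bundle. Join them through an unused guard of that bundle. A visit that lists $h$ subpaths needs at most $h+1$ joins. So a bundle needs at most $(f+1)+(f/2+1)\le\kappa-1$ joins, and it has enough guards besides the first.

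The result is a simple path that avoids $R$ and contains all hidden vertices of the group. Delete the part before its first hidden vertex, and call the remainder $P$.

The construction uses only the hidden vertices, guards and internal links of the group, and these are disjoint from those of other groups. The middle vertex of a link may come from the path of a bundle in another group. It is exposed, however, so it is not on any hidden subpath of that group.
\end{proof}

We run the filter on views as in Lemma~\ref{lem:filter}, and then apply Lemma~\ref{lem:assemble}.

\begin{lemma}\label{lem:merge}
The merging takes $O(\log_k n)$ passes over views and $\Ot(nk^5)$ space. W.h.p.\ the following holds, however the remaining free vertices are later arranged into further guarded paths. The edges of $G[W_0]$ with an end that is hidden or exposed after the merging join only $\Ot(nk^3)$ pairs of nodes.
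\end{lemma}
\begin{proof}
Lemmas~\ref{lem:filter} and~\ref{lem:entries} give the resource bounds and leave $\Ot(nk^3)$ unsettled edges. Another $\Ot(nk^3)$ edges touch exposed vertices. Every other edge in question is settled by (c). It is thus an edge $uv$ where $u$ is hidden and $v$ has an entry pointing to the group of $u$. The node of $u$ is the hidden set of that group, so the entry determines the nodes of both $u$ and $v$. There are $\Ot(nk^3)$ entries.
\end{proof}

\section{Final algorithm}\label{sec:final}

\subsection{Algorithm}
We start with $W=V$ and $\Delta=n$, so that $\II(\Delta)$ holds. While $\Delta>k^3$, we run the following \emph{phase} with $Q=nk^3/\Delta$.
\begin{enumerate}
\item Set $W_0\leftarrow W$ and $A\leftarrow W$.
\item While $|A|>Q$:
\begin{enumerate}
\item Extract bundles as in Section~\ref{sec:bundles}, and set $A\leftarrow A\cap W$.
\item In one pass over a view $E'$, count the $E'$-neighbours in $W$ of each vertex of $A$. Remove from $A$ the vertices with at most $\Delta/(\lambda k)$ such neighbours.
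\end{enumerate}
\item Expose the vertices still in $A$.
\item Merge the bundles of this phase into guarded paths as in Section~\ref{sec:merge}.
\item Set $\Delta\leftarrow\Delta/k$.
\end{enumerate}
A phase uses only vertices that were free at its start. Hence the guarded paths of all phases together form a system.

\subsection{Correctness and Analysis}

\begin{lemma}\label{lem:system}
W.h.p.\ the algorithm takes $O((\log_k n)^2)$ passes over views, uses $\Ot(nk^5)$ space, and outputs a system of cost $\Ot(nk^3)$.
\end{lemma}
\begin{proof}
Consider a phase that starts with $\II(\Delta)$, and an iteration of step 2 that starts with $|A|=a$. After step 2(a), Lemma~\ref{lem:bundles} gives $e_W(A)=\Ot(\Delta a/k^3)$. So the number of vertices left in $A$ after step 2(b) is at most
\[ 2e_W(A)\cdot\lambda k/\Delta=\Ot(a/k^2)\le a/k . \]
There are therefore at most $\log_k n+1\le\ell+1$ iterations. Steps 2 and 3 produce $\Ot(Q)$ bundles and exposed vertices, as Section~\ref{sec:merge} requires.

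Next we show that the phase establishes $\II(\Delta/k)$. Let $X$ be a set of vertices that are free at its end. Each of them left $A$ in some execution of step 2(b). Let $X_i$ be those that left in iteration $i$, and let $W_i$ be the free set at that time. In the view of that pass, at most $|X_i|\Delta/(\lambda k)$ edges inside $W_i$ meet $X_i$. By the definition of a view,
\[ e_{W_i}(X_i)\le |X_i|\Delta/k+3\lambda n . \]
Since $W\subseteq W_i$, summing over $i$ gives $e_W(X)\le|X|\Delta/k+\tau$.

There are at most $\log_k n$ phases, each with $O(\log_k n)$ passes. Between phases we keep only the skeleton and the status of each vertex, so the space is $\Ot(nk^5)$.

It remains to bound the cost. At the end $\Delta\le k^3$, so at most $nk^3+\tau$ edges have both ends free. For any other edge, consider the first phase in which one of its ends stops being free. The edge lies in $G[W_0]$ for that phase, and is covered by Lemma~\ref{lem:merge}. Summing over the phases gives cost $\Ot(nk^3)$.
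\end{proof}

Given the system, a certificate can be maintained under edge insertions in the obvious way. For each ordered pair $(\alpha,\beta)$ of nodes, we keep the two edges received so far whose ends in $\alpha$ come first and last on its path. This takes $\Ot(nk^3)$ bits.

This procedure is also a filter. Call a pair settled if it lies inside a node, or if inserting it would neither create a new pair of adjacent nodes nor move any of these first and last positions. The positions only move outwards, so settled pairs stay settled. When every edge of $G$ is settled, the stored edges form a certificate.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $2\le k\le n$, run the algorithm with parameter $k'=\max\{k^{1/5},\ell^C\}$, taking $E$ as the view in every pass. Compute a certificate with Lemma~\ref{lem:filter}, and apply Lemma~\ref{lem:dfs} with $F=\emptyset$. The space is $\Ot(nk'^5)=\Ot(nk)$. The number of passes is $O((\log_{k'}n)^2)=O((\log n/\log k)^2)$. The last assertion follows by taking $k=n^{\epsilon/2}$.
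\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparsifier}]
Lemma~\ref{lem:system} with $k=\ell^C$ shows that every graph has a system of cost $\Ot(n)$. Let $H$ be the union of its skeleton and a certificate. The summary consists of $H$ and the system, and Lemma~\ref{lem:dfs} gives the claim.
\end{proof}

\subsection{Random order streams}
We finally show that one pass in random order supplies all the views we need.

\begin{lemma}\label{lem:block}
Let $E'$ be a uniformly random subset of $E$ of size $\rho|E|$, where $\rho\ge1/(4\ell^2)$. Then $E'$ is a view with probability at least $1-2^{-n}$.
\end{lemma}
\begin{proof}
Let $B$ be $b$-describable, and put $\mu=\rho|B\cap E|$. If $\mu<32b$, then $|B\cap E|\le\lambda b$. Otherwise, the Chernoff bound for sampling without replacement~\cite{Hoeffding63} gives $|B\cap E'|\ge\mu/2$, except with probability $e^{-\mu/8}\le e^{-4b}$. In that case $|B\cap E|\le\lambda|B\cap E'|$. The union bound $\sum_{b\ge n}2^{b+1}e^{-4b}\le2^{-n}$ completes the proof.
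\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Take $k=\ell^C$, so that the algorithm of Lemma~\ref{lem:system} makes at most $\ell^2$ passes over views. Let $m'$ be the largest power of two not exceeding $|E|$. Since $G$ is connected, $m'\ge\ell^2$. Cut $\ell^2$ consecutive blocks of $\lfloor m'/\ell^2\rfloor\ge|E|/(4\ell^2)$ edges from the start of the stream. Each block is a uniformly random subset of $E$, so by Lemma~\ref{lem:block} all of them are views w.h.p. The blocks need not be independent of one another.

Use the $i$th block as the $i$th pass of the algorithm. Since $m'$ is not known in advance, run one copy for each of its $O(\log n)$ possible values, and stop any copy that exceeds the space bound. At the end of the pass, keep the copy with the correct value. W.h.p.\ it holds a system of cost $\Ot(n)$.

In the second pass, build a certificate by inserting every edge. Lemma~\ref{lem:dfs} then gives the DFS tree.
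\end{proof}

\section{Conclusion}
We showed that a DFS tree of an undirected graph can be computed in a constant number of passes with $O(n^{1+\epsilon})$ space, and in two passes with $\Ot(n)$ space when the order is random. In both cases the passes only build a sparse subgraph, and the sequential part of DFS takes place in memory.

Two questions remain open. For dynamic streams with semi-streaming space, our upper bound of $O((\log n/\log\log n)^2)$ passes does not match the lower bound of $\Omega(\log\log n)$. For insertion-only streams in adversarial order, we do not know whether a single pass can beat the $n^{3/2}$ space of~\cite{CTY26}. Theorem~\ref{thm:sparsifier} shows that a near-linear summary always exists, so what is missing is a way to maintain one as the edges arrive.

\end{document}
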